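\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title{Smooth rational curves and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

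\begin{abstract}
We show that no algorithm can decide whether a smooth, projective variety, given by equations over $\Q$, contains a smooth rational curve. The same holds for embeddings of $\p^d$ for every fixed $d\geq 1$, and for embeddings of any fixed smooth, projective curve. More precisely, up to finitely many exceptions, every recursively enumerable set of integers is the set of integral parameters for which the members of a suitable smooth, projective family contain $\p^d$.
\end{abstract}

\maketitle

Let $X$ be a projective variety, given by equations with rational coefficients. Using elimination theory one can check whether $X$ contains a line, a smooth conic, or a smooth rational curve of any other prescribed degree. We prove that there is no such test if the degree is left unspecified.

\begin{defn}[Embedding problem]\label{emb.defn}
Fix a variety $Y$. The {\it embedding problem for $Y$} asks for an algorithm that takes the equations of a variety $X$ and decides whether $X_{\C}$ has a closed subvariety isomorphic to $Y_{\C}$.

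We view number fields as subfields of $\C$. If no field is mentioned, then points, subvarieties and morphisms are over $\C$. Curves are irreducible, and all embeddings are closed.
\end{defn}

For affine varieties the problem was studied by Kanel-Belov and Chilikov \cite{KC}. They prove that it is undecidable for $Y=\A^s$ with a suitable large $s$; one can take $s=11$, see \cite[Sec.1]{Kol}. They also treat the affine line, but over ${\mathbb R}$. Their proof combines Denef's encoding of the integers by a polynomial Pell equation \cite{Den} with Koll\'ar's description of the affine lines on the corresponding surface \cite{Kol}. A closely related theorem on non-constant polynomial solutions is due to Pheidas and Zahidi \cite{PZ}. These arguments recover the value of a polynomial at a point from a divisibility relation, a tool that is not available for rational functions.

On the projective side, the existence of a rational section of a map to $\p^2$ is undecidable \cite{KR}, and so is the existence of an automorphism that moves a given point into a given subvariety \cite{Po1}; see \cite{Po2} for a survey. Here we settle the embedding problem for all projective spaces.

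\begin{thm}\label{Pd.thm}
Fix $d\geq 1$. There is no algorithm that decides, for a smooth, projective variety $X$ over $\Q$, whether $X_{\C}$ contains a subvariety isomorphic to $\p^d$.
\end{thm}

The case $d=1$ extends to all curves.

\begin{thm}\label{curve.thm}
Fix a smooth, projective curve $Y$ over $\bar\Q$ and an integer $g\geq 0$. For smooth, projective varieties $X$ over $\bar\Q$, both of the following questions are undecidable.
\begin{enumerate}
\item Does $X$ contain a curve isomorphic to $Y$?
\item Does $X$ contain a smooth curve of genus $g$?
\end{enumerate}
\end{thm}

Both theorems follow from a more precise result. It shows that undecidability occurs within a single family, so the dimension, the Hilbert polynomial and the diffeomorphism type of $X$ can all be fixed.

\begin{thm}\label{family.thm}
Let $Y$ be either $\p^d$ or a smooth, projective curve over $\bar\Q$, and let $P\in \Z[\tau,n_1,\dots,n_r]$. There is a number field $k$, a dense, open $U\subset \A^1_k$ and a smooth, projective morphism $X\to U$, whose geometric fibers are connected and have ample canonical class, such that the following are equivalent for every integer $c\in U$.
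\begin{enumerate}
\item $P(c,\bn)=0$ has a solution $\bn\in \Z^r$.
\item $Y$ embeds into $X_c$ over $k$.
\item $Y$ embeds into $X_c$ over $\C$.
\end{enumerate}
If $Y=\p^d$ then we can take $k=\Q$. If $Y$ is a curve of genus $g$, then the smooth curves of genus $\leq g$ on $X_c$ are all isomorphic to $Y$, and they correspond bijectively to the solutions in (1).
\end{thm}

Smoothness of the curves is essential for our proof. For $Y=\p^1$, each of our varieties $X_c$ contains infinitely many singular rational curves. Thus we do not settle whether the existence of an arbitrary rational curve is decidable, nor Hilbert's tenth problem for $\C(t)$.

\medskip

Section~\ref{sec.ex} explains the local mechanism of the construction and derives Theorems~\ref{Pd.thm}--\ref{curve.thm} from Theorem~\ref{family.thm}.

In Section~\ref{sec.cover} we construct a double cover of the curve $Y$ whose maps to a certain Abelian variety are all known. It gives a fibration $T\to Y$ whose sections are indexed, up to 2-torsion, by $\Z^r$. We do not try to list the other curves of low genus on $T$. Instead we show in Section~\ref{sec.kummer} that each of them meets one of finitely many finite sets at least twice, hence acquires a singularity when these sets are pinched to points. In Section~\ref{sec.pinch} we also give each section a cusp, and then remove the cusp from exactly those sections that solve the Diophantine equation.

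The step from $\p^1$ to $\p^d$ is in Section~\ref{sec.sym}; it uses symmetric powers and the connectedness theorem of Fulton and Hansen. Up to this point the ambient varieties are singular. We replace them by smooth ones in Section~\ref{sec.smooth}.

\section{Examples and applications}\label{sec.ex}

Being an embedding is an open condition, while we would like it to express an equation. The next example shows how a birational modification achieves this.

\begin{exmp}\label{local.exmp}
Pinch the origin of $\A^2_{tx}$, that is, pass to the spectrum of the subring $\C+(t,x)^2\subset \C[t,x]$. Then every line $(x=nt)$ turns into a cuspidal curve. Now add
$$
h:=\frac{t^4}{(x-5t)^2+t^3}
$$
as a new coordinate. Along the line $(x=nt)$ it equals $t^2/\bigl((n-5)^2+t\bigr)$. Thus the cusp disappears if $n=5$, and stays for every other $n$.
\end{exmp}

\begin{say}[Proof of Theorems~\ref{Pd.thm}--\ref{curve.thm}]\label{deduce.say}
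By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, every recursively enumerable set $S\subset \Z$ is of the form
$$
S=\{c\in \Z: P(c,\bn)=0 \mbox{ for some } \bn\in\Z^r\}.
$$
Choose a non-recursive $S$ and let $X\to U$ be given by Theorem~\ref{family.thm}. (For (\ref{curve.thm}.2) use any curve $Y$ of genus $g$ over $\bar\Q$.) The equations of $X_c$ are obtained by substituting $c$ into a fixed finite list of equations, and only finitely many integers lie outside $U$. So an algorithm for any of our problems would decide membership in $S$. \qed
\end{say}

\begin{exmp}
There is a smooth, projective family $X\to U\subset\A^1_{\Q}$ such that, for every integer $c\in U$, the fiber $X_c$ contains a smooth rational curve iff $c$ is a prime.
\end{exmp}

For given $X\subset \p^N$ and $e$, one can decide whether there is an embedding $\p^1\to X$ of degree $\leq e$. Thus Paragraph~\ref{deduce.say} also gives the following.

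\begin{cor}
There is a smooth, projective family $X\subset \p^N\times U$ over $\Q$ for which the smallest degree of a smooth rational curve on $X_c$, when there is one, is not bounded by any computable function of the integer $c$. \qed
\end{cor}

\section{Double covers with few maps}\label{sec.cover}

We need a base change that creates no new maps to an Abelian variety. The strategy of proving this for the generic member of a family and then specializing was used by Moret-Bailly for elliptic curves \cite{MB}.

\begin{prop}\label{cover.prop}
Let $Y$ be a smooth, projective curve of genus $g$ over $\bar\Q$ and $m_0$ an integer. Over some number field $k$ there is a point $a\in Y(k)$, a smooth, connected double cover $p:C\to Y$ with involution $\iota$, an Abelian variety $A$ and a non-constant morphism $\pi:C\to A$ with the following properties.
\begin{enumerate}
\item $A_{\C}$ is simple, $\dim A\geq 2g+2$ and $\pi\circ\iota=-\pi$.
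\item $p$ has at least $m_0$ branch points.
\item $p^{-1}(a)$ consists of two $k$-points, and $\pi$ maps both of them to $0$.
\item Every morphism $C_{\C}\to A_{\C}$ equals $n\pi+\epsilon$ for some $n\in \Z$ and $\epsilon\in A(\C)$.
\end{enumerate}
If $Y=\p^1$ then we can take $k=\Q$.
\end{prop}

\begin{say}[Results used in the proof]\label{used.say}
We rely on the following three theorems.

(\ref{used.say}.1) If $f\in\Q[x]$ has degree $\ell\geq 5$ and Galois group $S_\ell$, then the geometric endomorphism ring of the Jacobian of $\bigl(w^2=f(x)\bigr)$ is $\Z$ \cite{Zar}.

(\ref{used.say}.2) Given an Abelian scheme over a dense, open $V\subset \A^1_k$, where $k$ is a number field, there is a $\lambda\in V(k)$ such that the geometric fiber over $\lambda$ and the geometric generic fiber have the same endomorphism ring \cite{Mas}; see also \cite{Noo}.

(\ref{used.say}.3) If $B_1,B_2$ are smooth, connected curves with finite morphisms to $\A^1_{\C}$, then $B_1\times_{\A^1}B_2$ is connected and its fundamental group surjects onto $\pi_1(B_2)$ \cite[Sec.7]{Kol}.
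\end{say}

\begin{say}[Proof of Proposition~\ref{cover.prop}]\label{cover.pf}
Choose a monic $f$ as in (\ref{used.say}.1), of odd degree $\ell\geq\max\{4g+5,m_0\}$. Let $H$ be the smooth compactification of $H^\circ:=\bigl(w^2=f(x)\bigr)$ and set $A:=\jac(H)$. We embed $H$ into $A$ by sending its unique point at infinity to $0$. Then $-1$ induces the hyperelliptic involution on $H$.

Pick $a\in Y(\bar\Q)$ and set $Y^\circ:=Y\setminus\{a\}$. Choose a non-constant regular function $u$ on $Y^\circ$ that has a pole of even order at $a$, and such that $du$ has only simple zeros. For $Y^\circ=\A^1_s$ we take $u=s^2$. In the other cases a general section of $\OO_Y\bigl((2g+2)a\bigr)$ works, since the sections generate the 2-jets at every point of $Y^\circ$. Let $k$ be a field of definition of $Y,a$ and $u$. For $\lambda\in \A^1$ consider
$$
C_\lambda^\circ:=\bigl(w^2=f(u+\lambda)\bigr)=Y^\circ\times_{\A^1}H^\circ,
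\eqno{(\ref{cover.pf}.1)}
$$
where $Y^\circ$ maps to $\A^1$ by $u+\lambda$. At $a$ the function $f(u+\lambda)$ has a pole of even order, whose leading coefficient does not depend on $\lambda$. Adding two points over $a$ to each $C_\lambda^\circ$, we thus get a flat, proper family of double covers $C_\lambda\to Y$. Its total space ${\mathcal C}$ is smooth, and it contains $Y^\circ\times H^\circ$ as a dense, open subset.

The zeros of $f(u+\lambda)$ have multiplicity $\leq 2$, so every $C_\lambda$ has at worst nodes. Let $V\subset \A^1$ be the open set over which the $C_\lambda$ are smooth, and $\bar\eta$ its geometric generic point.

\medskip
{\it Claim \ref{cover.pf}.2.} $\Hom\bigl(\jac(C_{\bar\eta}),A_{\bar\eta}\bigr)$ has rank $\leq 1$.
\medskip

Proof. All these homomorphisms are defined over one finite extension of $\C(V)$. By specializing at a general $\lambda_0\in V(\C)$, they inject into the space of morphisms of Hodge structures
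$$
H^1(A,\Q)\to H^1(C_{\lambda_0},\Q),
$$
and the images of the resulting morphisms are pointwise fixed by a finite index subgroup of $\pi_1(V,\lambda_0)$. This fundamental group is generated by loops around the points of $\A^1\setminus V$, and these loops act unipotently by the Picard--Lefschetz formula. A vector that is fixed by a positive power of a unipotent operator is fixed by the operator itself. Hence the images are fixed by all of $\pi_1(V,\lambda_0)$.

By the global invariant cycle theorem \cite[4.1.1]{Del}, the fixed subspace is a quotient of the first cohomology of a smooth compactification of ${\mathcal C}$. The latter is $H^1(Y,\Q)\oplus H^1(H,\Q)$. The simple Hodge structure $H^1(A,\Q)$ occurs in it only once, since $\dim A>g$, and its endomorphism algebra is $\Q$. \qed
\medskip

Applying (\ref{used.say}.2) to the family $\jac(C_\lambda)\times A$, we get a $\lambda\in V(k)$ for which $\Hom\bigl(\jac(C_\lambda)_{\C},A_{\C}\bigr)$ has rank $\leq 1$. Set $C:=C_\lambda$ and let $\pi$ be the composite $C\to H\subset A$. Properties (1--2) are clear. The two points over $a$ map to $0$. They are rational if $Y=\p^1$, since $f(s^2+\lambda)$ is monic; otherwise we enlarge $k$.

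Finally, a morphism $C\to A$ acts on $H_1$ as $n\pi_*$ for some $n\in\Q$. By (\ref{cover.pf}.1) and (\ref{used.say}.3), the map $\pi_*:H_1(C,\Z)\to H_1(H,\Z)=H_1(A,\Z)$ is surjective. Thus $n\in\Z$, proving (4). \qed
\end{say}

\section{Curves on Kummer fibrations}\label{sec.kummer}

\begin{defn}\label{T.defn}
With the notation of Proposition~\ref{cover.prop}, for $r\geq 1$ set
$$
T:=(C\times A^r)/(\iota,-1),\qtq{with projection} \rho:T\to Y.
$$
Let $\Delta\subset Y$ be the branch locus of $p$. The fiber of $\rho$ over a point of $Y\setminus\Delta$ is $A^r$. Over $b\in\Delta$ we have a double fiber, whose reduction is $A^r/\pm1$. Let $\Sigma_b$ be the image of the 2-torsion subgroup $A^r[2]$ in this fiber, and set $\Sigma:=\bigcup_b\Sigma_b$. The quotient map $C\times A^r\to T$ is \'etale over $T\setminus \Sigma$.

For $\bn\in\Z^r$ and $\epsilon\in A^r[2]$, the graph of $(n_1\pi,\dots,n_r\pi)+\epsilon:C\to A^r$ descends to a section
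$$
\sigma_{\bn,\epsilon}:Y\to T.
$$
By (\ref{cover.prop}.3), the point $o_\epsilon:=\sigma_{\bn,\epsilon}(a)$ does not depend on $\bn$. These are distinct, smooth points of $T$.
\end{defn}

\begin{lem}\label{section.lem}
Let $R$ be a smooth, projective curve of genus $\leq g$ and $\phi:R\to T$ a non-constant morphism.
\begin{enumerate}
\item $\phi(R)$ meets $\Sigma$.
\item Assume that $\phi^{-1}(\Sigma_b)$ has at most one point for every $b\in\Delta$. Then $\rho\circ\phi:R\to Y$ is an isomorphism, and it identifies $\phi$ with one of the $\sigma_{\bn,\epsilon}$.
\end{enumerate}
\end{lem}

Proof. The pull-back of $C\times A^r\to T$ to $R\setminus\phi^{-1}(\Sigma)$ extends to a smooth, possibly disconnected, double cover $\tilde R\to R$, with an equivariant map $\tilde R\to C\times A^r$. Since $C\times A^r$ is finite over $A^{r+1}$, each component of $\tilde R$ has a non-constant map to the simple Abelian variety $A$. Its genus is therefore at least $\dim A\geq 2g+2$. So $\tilde R\to R$ is connected and ramified, which gives (1).

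Let $m\geq 2$ be the number of its branch points. In case (2) these lie over distinct points of $\Delta$. Thus $m\leq |\Delta|$, and $\rho\circ\phi$ is non-constant, say of degree $e$. Then $\tilde R\to C$ also has degree $e$, and the Hurwitz formula gives that
$$
e\bigl(2g(C)-2\bigr)\leq 2g(\tilde R)-2=4g(R)-4+m\leq 4g-4+|\Delta|=2g(C)-2.
$$
Since $g(C)\geq 2$, we get that $e=1$. So $\phi$ is a section, given by a morphism $\psi:C\to A^r$ such that $\psi\circ\iota=-\psi$. By (\ref{cover.prop}.4), $\psi=(n_1\pi,\dots,n_r\pi)+\epsilon$, and equivariance forces $2\epsilon=0$. \qed

\section{Creating and removing cusps}\label{sec.pinch}

\begin{say}[Pinching]\label{pinch.say}
Fix $M\geq 2$. Let $\Theta\subset T$ be the finite subscheme supported at the points of $\Sigma$ and at the $o_\epsilon$, and defined at each of them by the $M$th power of the maximal ideal. Consider the subalgebra of $\OO_\Theta$ consisting of those functions that
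\begin{enumerate}
\item are constant on the component of $\Theta$ at $o_\epsilon$, for each $\epsilon$, and
\item agree with the pull-back of a single element of $\OO_{Y,b}$ on the part of $\Theta$ supported on $\Sigma_b$, for each $b\in\Delta$.
\end{enumerate}
Its preimage in $\OO_T$ is the structure sheaf of a variety $T'$. We get a finite morphism $\nu:T\to T'$ that is an isomorphism outside $\Theta$; see \cite{Fer}. The construction is Galois invariant, so $T'$ is defined over $k$. An ample line bundle on $T$, trivialized along $\Theta$, descends to $T'$, hence $T'$ is projective.

Note that $\nu$ maps $\Sigma_b$ to one point $z_b$ and makes no other identifications. Its differential at $o_\epsilon$ is $0$, and $\rho$ descends to a morphism on the complement of the points $\nu(o_\epsilon)$.
\end{say}

\begin{say}[A function that tests the equation]\label{h.say}
Let $P\in\Z[\tau,n_1,\dots,n_r]$ have degree $\leq\delta$ in the $n_i$, where $\delta\geq 1$. As in \cite{Den} and \cite{Po1}, we read off the integers $n_i$ from the differential of multiplication by $n_i$.

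Choose $a_+\in p^{-1}(a)$ and a local parameter $t$ of $C$ at $a_+$. Let $x\in\m_{A,0}$ be such that $\pi^*x$ has the smallest possible order $e$ at $a_+$, scaled so that $\pi^*x=t^e+\cdots$. Since $[n]^*x\equiv nx \bmod \m_{A,0}^2$, we have
$$
(n\pi)^*x=nt^e+O(t^{e+1})\qtq{for every} n\in\Z.
$$
Let $x_i$ be the pull-back of $x$ from the $i$th factor of $A^r$. We identify the completion of $T$ at $o_0$ with that of $C\times A^r$ at $(a_+,0)$. Set $\mu:=e\delta$ and
$$
G:=t^{\mu}P\bigl(\tau,x_1/t^e,\dots,x_r/t^e\bigr).
$$
This is a polynomial in $\tau,t,x_1,\dots,x_r$, and
$$
\sigma_{\bn,0}^*G=P(\tau,\bn)\,t^{\mu}+O(t^{\mu+1}).
\eqno{(\ref{h.say}.1)}
$$
Sections of a sufficiently ample line bundle on $T$ can have arbitrarily prescribed jets of a given order at finitely many points. Thus there are sections $s_0,s_1$ over $k$, with $s_0$ depending polynomially on $\tau$, such that, in suitable local trivializations,
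$$
\begin{array}{llll}
s_0\equiv G^2+t^{2\mu+1}, & s_1\equiv t^{2\mu+2} & \bmod\ \m^{2\mu+3} & \mbox{at $o_0$,}\\
s_0\equiv 1, & s_1\equiv 0 & \bmod\ \m^{M} & \mbox{at the other points of $\Theta$.}
\end{array}
\eqno{(\ref{h.say}.2)}
$$
Now substitute an integer $c$ for $\tau$ and set $h:=s_1/s_0$. By (\ref{h.say}.1), the order of $\sigma_{\bn,0}^*s_0$ at $a$ is $2\mu+1$ if $P(c,\bn)=0$, and $2\mu$ otherwise. If $\epsilon\neq 0$ then $h$ is regular at $o_\epsilon$ and vanishes there to order $\geq 2$. This proves the following.

\medskip
{\it Claim \ref{h.say}.3.} The function $h\circ\sigma_{\bn,\epsilon}$ vanishes at $a$. The zero is simple iff $\epsilon=0$ and $P(c,\bn)=0$. \qed
\end{say}

The graph of $h$ may contain copies of $\p^1$ over the points where $s_0=s_1=0$. We dispose of these by letting $h$ take values in a singular curve.

\begin{defn}\label{Z.defn}
Let $Q$ be the nodal cubic whose normalization $\kappa:\p^1\to Q$ identifies $1$ and $-1$. Note that $\kappa$ is an immersion. Set
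$$
\Gamma_c:=\bigl(y_0s_1=y_1s_0\bigr)\subset T\times\p^1_{y_0y_1}
\qtq{and}
Z_c:=(\nu\times\kappa)(\Gamma_c)\subset T'\times Q.
$$
We give $Z_c$ the reduced structure; it need not be irreducible.

By (\ref{h.say}.2), $h$ is a regular function on $T'$ near $z_b$, and $h(z_b)=0$. So, over a neighborhood of $z_b$, $Z_c$ is the graph of $\kappa\circ h$ and the projection $Z_c\to T'$ is an isomorphism. We also write $z_b$ for the corresponding point of $Z_c$.
\end{defn}

\begin{prop}\label{Z.prop}
The smooth curves of genus $\leq g$ on $Z_c$ correspond bijectively to the solutions $\bn\in\Z^r$ of $P(c,\bn)=0$. Each of them is the image of an embedding $Y\to Z_c$ defined over $k$.
\end{prop}

Proof. Let $R\subset Z_c$ be a smooth curve of genus $\leq g$. Since $Q$ is singular, $R$ is not contained in a fiber of $T'\times Q\to T'$. So $R\to T'$ lifts to a non-constant $\phi:R\to T$. By (\ref{section.lem}.1), $\phi(R)$ meets $\Sigma$, where $s_0$ does not vanish. Therefore $h\circ\phi$ is a rational function on $R$, and the inclusion $R\subset Z_c$ is the morphism
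$$
(\nu\circ\phi,\ \kappa\circ h\circ\phi):R\to T'\times Q.
$$
It sends all of $\phi^{-1}(\Sigma_b)$ to $z_b$, hence $\phi^{-1}(\Sigma_b)$ has at most one point. By (\ref{section.lem}.2), $R\cong Y$ and the inclusion is one of the maps
$$
j_{\bn,\epsilon}:=(\nu\circ\sigma_{\bn,\epsilon},\ \kappa\circ h\circ\sigma_{\bn,\epsilon}):Y\to Z_c.
$$

It remains to see which of these are embeddings. Since $\rho$ descends away from the $\nu(o_\epsilon)$, the first coordinate of $j_{\bn,\epsilon}$ is injective, and it is an immersion on $Y\setminus\{a\}$. Its differential at $a$ is $0$. So $j_{\bn,\epsilon}$ is an embedding iff $h\circ\sigma_{\bn,\epsilon}$ is unramified at $a$. By Claim~\ref{h.say}.3, this holds iff $\epsilon=0$ and $P(c,\bn)=0$. The maps $j_{\bn,0}$ are defined over $k$, and they have distinct images since the $\sigma_{\bn,0}$ are distinct sections. \qed

\section{Projective spaces in symmetric powers}\label{sec.sym}

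In this section $Y=\p^1$ and $d\geq 2$. In the previous constructions we choose $|\Delta|\geq 3d+1$ and $M=d+1$.

\begin{prop}\label{sym.prop}
$\p^d$ embeds into $\sym^dZ_c$ iff $\p^1$ embeds into $Z_c$. If so, there is an embedding $\p^d\to\sym^dZ_c$ defined over $\Q$.
\end{prop}

\begin{say}[Symmetric powers]\label{sym.say}
We recall two standard facts, valid in characteristic $0$.

(\ref{sym.say}.1) If $V$ is affine, then the coordinate ring of $\sym^dV$ is generated by the functions $\tr\varphi:\sum[v_i]\mapsto\sum\varphi(v_i)$, where $\varphi\in\OO(V)$. Consequently, an embedding of projective schemes $V_1\subset V$ induces an embedding $\sym^dV_1\subset \sym^dV$, and adding a fixed effective 0-cycle of degree $d-1$ gives an embedding $V\to\sym^dV$.

(\ref{sym.say}.2) Let $D$ be normal and irreducible, $f:D\to\p^d$ a finite, surjective morphism of degree $m$, and $\psi:D\to V$ a morphism to a projective scheme. Then $y\mapsto\psi_*f^*[y]$ is a morphism $\p^d\to\sym^mV$, as one sees by passing to the Galois closure of $f$. It is constant only if $\psi$ is.
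\end{say}

The main point is to control those maps from $\p^d$ that land in a symmetric power of a fiber of $\rho$. For this we use the following; see also \cite[Secs.3.3--4]{Laz}.

\begin{say}[Connectedness theorems]\label{conn.say}
Let $f:D\to\p^d$ be as in (\ref{sym.say}.2), with $m\leq d$.

(\ref{conn.say}.1) $D$ has no nontrivial, connected, finite \'etale covers, and the closed set
$$
E:=\bigl\{q\in D: f^{-1}(f(q))=\{q\}\bigr\}
$$
has dimension $\geq d-m+1$ \cite{GL}.

(\ref{conn.say}.2) If $V$ is irreducible and projective, and the image of $V\to\p^d\times\p^d$ has dimension $>d$, then the preimage of the diagonal is connected \cite{FH}.
\end{say}

\begin{lem}\label{lowdeg.lem}
Let $f:D\to\p^d$ and $E$ be as in Paragraph~\ref{conn.say}, and let $B$ be an Abelian variety.
\begin{enumerate}
\item Every morphism $D\to B$ is constant.
\item A non-constant morphism $\psi:D\to B/\pm1$ maps some point of $E$ into the image of $B[2]$.
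\item If $m<d$ then every morphism from $D$ to $B/\pm1$ or to $\p^1$ is constant.
\end{enumerate}
\end{lem}

Proof. By (\ref{conn.say}.1), a morphism $D\to B$ lifts through multiplication by $n$, for every $n\geq 1$. So the degree of the pull-back of an ample class on any curve of $D$ is divisible by every $n^2$, hence zero. This shows (1).

For (2), let $D'$ be the normalization of a component of $D\times_{B/\pm1}B$ that dominates $D$. By (1), $D'\to D$ has degree 2. Its involution $j$ is compatible with $-1$ on $B$. Take any curve in $E$, and let $R\subset D'$ be a curve that dominates it. Since $R\times D'\to\p^d\times\p^d$ is finite, $R\times_{\p^d}D'$ is connected by (\ref{conn.say}.2). By the definition of $E$, it is the union of the two closed sets
$$
\{(q,q):q\in R\}\qtq{and}\{(q,j(q)):q\in R\}.
$$
These must meet, so $j$ has a fixed point on $R$, and this point maps to $B[2]$. Let $E_0\subset E$ be the set of points that $\psi$ maps into the image of $B[2]$. We have shown that $E_0$ meets every curve in $E$. Since $\dim E\geq 1$, this gives (2).

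If $m<d$ then $\dim E\geq 2$, so $E_0$ cannot be finite. It thus contains a curve, whose image in $\p^d$ is contracted by the morphism $\p^d\to\sym^m(B/\pm1)$ of (\ref{sym.say}.2). A morphism from $\p^d$ that contracts a curve is constant, a contradiction. Finally, $\p^1$ is the quotient of an elliptic curve by $\pm1$. \qed

\begin{say}[Proof of Proposition~\ref{sym.prop}]\label{sym.pf}
Set $Z:=Z_c$. If $\p^1$ embeds into $Z$, then it does so over $\Q$ by Proposition~\ref{Z.prop}, and (\ref{sym.say}.1) gives $\p^d=\sym^d\p^1\subset\sym^dZ$.

Conversely, let $\phi:\p^d\to\sym^dZ$ be an embedding. It lifts to a morphism $(\psi_1,\dots,\psi_d):\tilde D\to Z^d$ on some normal, irreducible, finite Galois cover $\tilde D\to\p^d$, and the Galois group permutes the $\psi_i$. We may assume that $\psi_1$ is non-constant. Taking the quotient by its stabilizer, we get a normal cover $f:D\to\p^d$ of degree $m\leq d$ and a non-constant $\psi:D\to Z$. Since $D$ is normal, the two coordinates of $\psi$ lift to
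$$
\psi_T:D\to T\qtq{and}\psi_Q:D\to\p^1.
$$

If $m<d$ then $\psi_Q$ and $\rho\circ\psi_T$ are constant by (\ref{lowdeg.lem}.3). Then $\psi_T$ maps to $A^r$ or to $A^r/\pm1$, so it is also constant by Lemma~\ref{lowdeg.lem}. This is impossible. Thus $m=d$ and
$$
\phi(y)=\psi_*f^*[y]\qtq{for every} y\in\p^d.
$$
There are 3 cases; we show that the first two cannot occur.

\medskip
{\it Case \ref{sym.pf}.1: $\psi_T$ is constant.} Then $\psi(D)$ is a copy of $Q$, so $\phi$ embeds $\p^d$ into $\sym^dQ$. The latter is integral of dimension $d$, hence it is isomorphic to $\p^d$. However, the finite, birational morphism $\sym^d\p^1\to\sym^dQ$ is not injective, so $\sym^dQ$ is not normal.

\medskip
{\it Case \ref{sym.pf}.2: $\psi_T$ is non-constant but $\rho\circ\psi_T$ is constant.} By Lemma~\ref{lowdeg.lem}, the value of $\rho\circ\psi_T$ is some $b\in\Delta$, and there is a $q\in E$ such that $\psi_T(q)\in\Sigma_b$. Set $y:=f(q)$; then $\phi(y)=d[z_b]$.

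Let $\varphi$ be a regular function on $Z$ near $z_b$. There $Z$ is isomorphic to $T'$, so (\ref{pinch.say}.2) and the constancy of $\rho\circ\psi_T$ show that
$$
\psi^*\varphi-\varphi(z_b)\in\m_{D,q}^{d+1}.
$$
Take a line through $y$, with local parameter $s$. Each of the $d$ points lying over it moves along an arc that is centered at $q$ and parametrized by $s^{1/i}$ for some $i\leq d$. Thus $\phi^*\tr\varphi-d\varphi(z_b)$ has order at least $(d+1)/d>1$ in $s$. By (\ref{sym.say}.1), the differential of $\phi$ at $y$ is $0$, so $\phi$ is not an embedding.

\medskip
{\it Case \ref{sym.pf}.3: $\rho\circ\psi_T$ is non-constant.} By (\ref{sym.say}.2) it induces a non-constant morphism
$$
v:\p^d\to\sym^d\p^1\cong\p^d,
$$
which is therefore finite and surjective. If $v$ is given by forms of degree $e$, then its ramification divisor has degree $(d+1)(e-1)$.

For $b\in\Delta$ let $L_b\subset\sym^d\p^1$ be the hyperplane of those cycles that contain $b$. The divisors $v^*L_b$ have degree $e$, and no two of them have a common component. If every component of $v^*L_b$ is multiple, then $v^*L_b$ contributes at least $e/2$ to the degree of the ramification divisor. This can happen for at most $2d+1$ values of $b$. Since $|\Delta|\geq 3d+1$, there are distinct $b_1,\dots,b_d\in\Delta$ such that $v^*L_{b_i}$ has an irreducible component $F_i$ of multiplicity 1.

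Let $W_i\subset\sym^dZ$ be the reduced subscheme of those cycles that contain $z_{b_i}$. We claim that $\phi(F_i)\subset W_i$. Indeed, $F_i$ dominates $L_{b_i}$, so $v(y)$ consists of $d$ distinct points for general $y\in F_i$. Thus $f$ is \'etale over $y$, and exactly one point $q\in f^{-1}(y)$ maps to $b_i$. Since $F_i$ has multiplicity 1, the differential of $\rho\circ\psi_T$ at $q$ is nonzero. On the other hand, the differential of $\rho$ vanishes along $\rho^{-1}(b_i)\setminus\Sigma$, since this is a double fiber. So $\psi_T(q)\in\Sigma_{b_i}$, that is, $\psi(q)=z_{b_i}$.

The only point of $W_1\cap\dots\cap W_d$ is $\sum_i[z_{b_i}]$. Near it, $\sym^dZ$ is \'etale locally $Z^d$, and $W_i$ is obtained by setting the $i$th coordinate equal to $z_{b_i}$. So the scheme theoretic intersection of the $W_i$ is a reduced point. Since $\phi$ is an embedding, the scheme $F_1\cap\dots\cap F_d$ has length $\leq 1$. By B\'ezout's theorem, the $F_i$ are then linearly independent hyperplanes. Thus $F_1\cap\dots\cap F_{d-1}$ is a line, and $\phi$ embeds it into
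$$
[z_{b_1}]+\dots+[z_{b_{d-1}}]+Z\subset\sym^dZ,
$$
which is isomorphic to $Z$ by (\ref{sym.say}.1). \qed
\end{say}

\section{Proof of Theorem~\ref{family.thm}}\label{sec.smooth}

Resolving the singularities of $Z_c$ would undo the pinching. Instead, we put $Z_c$ into a smooth variety that has no other curves of low genus.

\begin{prop}\label{smooth.prop}
Let $F$ be a field of characteristic $0$ and $Z\subset\p^N_F$ a closed subscheme, where $N\geq 1$. Let $W$ be a smooth, projective, geometrically connected $F$-variety of dimension $\geq 2N$, and $w\in W(F)$. Then there is a smooth, geometrically connected, closed subvariety $X\subset\p^N\times W$ with ample canonical class such that
\begin{enumerate}
\item $Z\times\{w\}\subset X$ and
\item the projection $X\setminus(Z\times\{w\})\to W$ has finite fibers.
\end{enumerate}
\end{prop}

Proof. Let $I$ be the ideal sheaf of $Z\times\{w\}$ and $L$ a very ample line bundle on $\p^N\times W$ such that $I\otimes L$ is globally generated. Fix a large $j\geq\dim W$ and set $V:=H^0(I\otimes L^{j+1})$. Let $X$ be the zero scheme of a general $(f_1,\dots,f_N)\in V^N$. Since $F$ is infinite, the properties of a general $X$ can be checked over $\bar F$.

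By Bertini's theorem, $X$ is smooth of codimension $N$ outside $Z\times\{w\}$. At a point of $Z\times\{w\}$, differentiation along $W$ gives a surjection from $V$ to $T_w^*W$, since $I$ contains the ideal of $\p^N\times\{w\}$. The tuples whose differentials are dependent at this point thus have codimension at least $\dim W-N+1>\dim Z$. So $X$ is smooth everywhere. It is a complete intersection of ample divisors, hence connected, and $K_X$ is ample for large $j$ by the adjunction formula.

To check (2), fix $x\in W$ and set $\Pi_x:=(\p^N\times\{x\})\setminus(Z\times\{w\})$. Let $S\subset\Pi_x$ be irreducible and positive dimensional. Some section of $I\otimes L$ does not vanish on $S$, and the restrictions of the sections of $L^j$ to $S$ span a space of dimension $\geq j+1$. So vanishing on $S$ imposes at least $j+1$ conditions on $V$.

If $X\cap\Pi_x$ is infinite then, for some $i$, $f_i$ vanishes on a positive dimensional irreducible component of $(f_1=\dots=f_{i-1}=0)\cap\Pi_x$. Therefore such tuples have codimension at least $j+1>\dim W$ in $V^N$. As $x$ varies, they do not fill up a dense subset. \qed

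\begin{say}[End of the proof]
If $Y$ is a curve, set $Z_c^*:=Z_c$, and choose an embedding $T'\times Q\subset\p^N_k$. If $Y=\p^d$ with $d\geq 2$, start with the construction for $\p^1$ as in Section~\ref{sec.sym}, set $Z^*_c:=\sym^dZ_c$, and choose an embedding $\sym^d(T'\times Q)\subset\p^N_{\Q}$.

Since $s_0$ is a polynomial in $\tau$, the $\Gamma_c$ are fibers of a closed subscheme $\Gamma\subset T\times\p^1\times\A^1_\tau$. The image of $\Gamma$, respectively of its $d$-fold fiber product over $\A^1_\tau$, is a closed subscheme ${\mathcal Z}\subset\p^N\times\A^1_\tau$ whose reduced fiber over $c$ is $Z_c^*$.

Apply Proposition~\ref{smooth.prop} over $k(\tau)$ to the generic fiber of ${\mathcal Z}$, with $W$ a large power of $A$ and $w=0$. The result spreads out to a smooth, projective family $X\to U$ over a dense, open $U\subset\A^1_k$, all of whose fibers satisfy the conclusions of Proposition~\ref{smooth.prop}.

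Every morphism to $W$ from $\p^d$, or from a smooth curve of genus $\leq g$, is constant. So, by (\ref{smooth.prop}.2), every such subvariety of $X_c$ lies in $Z_c^*\times\{0\}$. Conversely, $Z_c^*\times\{0\}\subset X_c$. Theorem~\ref{family.thm} now follows from Propositions~\ref{Z.prop} and~\ref{sym.prop}. \qed
\end{say}

\begin{ques}
Is the embedding problem undecidable for every smooth, projective $Y$ of positive dimension? Given a finite morphism $Y\to\p^d$, one can pull back the fibration $\sym^dT\to\p^d$ to $Y$. What is missing is a substitute for Lemma~\ref{lowdeg.lem}, which would control the copies of $Y$ that do not dominate the base.
\end{ques}

\end{document}
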